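# Sharp polaron-molecule transition of the Fermi polaron in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an impurity with a zero-range attraction to a two-dimensional Fermi sea of equal-mass particles undergoes a sharp ground-state transition. The sea is infinite and the number of particle-hole excitations is unrestricted. At weak attraction the ground state is a polaron with $Z$ factor close to one, and the molecule residue is exactly zero. At strong attraction the ground state is a molecule with residue close to one, and the polaron $Z$ factor is exactly zero. The evidence for this transition has so far been numerical, and lattice simulations have suggested a smooth crossover instead. The proof does not determine the critical coupling or the order of the transition.

## I. INTRODUCTION

Ultracold atoms make it possible to follow a single impurity in a Fermi sea (FS) from weak to strong attraction, both in three dimensions (3D) [1] and in two dimensions (2D) [2]. A weakly attracted impurity forms a polaron, dressed by particle-hole (p-h) pairs [3]. A strongly attracted one captures a fermion and forms a molecule. Whether these are two phases or the two ends of a crossover depends on the dimension. Diagrammatic Monte Carlo (DiagMC) finds a transition in 3D [4], whereas the exact one-dimensional solution has none [5].

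In 2D the coupling is measured by $\eta=\frac12\ln(2\varepsilon_F/\varepsilon_B)$, with $\varepsilon_B$ the two-body binding energy. The simplest variational states show no transition [6], but better ones do [7,8]. Vlietinck, Ryckebusch, and Van Houcke [9] resummed the DiagMC series through order eight and found $\eta_c=-0.95\pm0.15$. Kroiss and Pollet obtained $-1.1\pm0.2$ [10]. Bour *et al.* [11] pointed out that these calculations treat the two branches separately, and concluded from lattice simulations that the change is a smooth crossover. Recent lattice work again finds a level crossing [12].

The rigorous results known to us concern the construction and stability of the model [13–16] and its energy at weak coupling. For the latter, Mitrouskas [17] proved that the 1p-h energy is asymptotically exact for impurity-to-fermion mass ratios above 1.225. These results do not decide whether the infinite system has a polaron or a molecule as its ground state.

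In this work we prove, for the mass-balanced model of Ref. [9], that each of the two residues is positive on one half-line of $\eta$ and identically zero on another. We first show that the model approaches a free impurity or a free dimer at the two ends of the $\eta$ axis. We then control the gapless excitations near the Fermi surface by an induction over energy scales.

We use the pair operator of Refs. [13,15], and the splitting of its exchange term into even and odd parts as in Refs. [14,18]. Pull-through formulas and scale-by-scale infrared analysis go back to Refs. [19,20]. That recoil can remove the orthogonality catastrophe is a known physical idea [21].

## II. FORMALISM

### Model

We set $\hbar=2m=k_F=1$ and work in the Fock space $\mathcal F$ of particles and holes above $|{\rm FS}\rangle$, in infinite volume. Let $c_k$ annihilate a fermion of the sea, and put $\xi_k=k^2-1$, $\omega_k=|\xi_k|$, and $c(g)=\int g(k)c_k\,dk$. We call $\|c(g)\|=\|g\|$ the Pauli bound.

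Excitations are annihilated by $d_k=c_k$ for $|k|>1$ and by $d_k=c^\dagger_{-k}$ for $|k|<1$. Their energy is $H_f=\int\omega_kd_k^\dagger d_k$ and their momentum is $P_f=\int k\,d_k^\dagger d_k$. The charge $Q$ is the number of particles minus the number of holes. In the frame of the impurity [22], at total momentum $p$,

$$H(p)=H_0-G\,\Psi^\dagger\Psi,\qquad H_0=P^2+H_f,\qquad P=p-P_f, \tag{1}$$

$$\Psi=c(\chi),\qquad \frac1G=\int\frac{\chi(k)\,dk}{2k^2+B},\qquad B=\frac{\varepsilon_B}{\varepsilon_F}=2e^{-2\eta}. \tag{2}$$

Here $\chi$ is the indicator of $|k|<\Lambda$, and the zero-range limit is $\Lambda\to\infty$ at fixed $B$. At finite $\Lambda$, all Hamiltonians below have the form domain of $H_0$.

Let $E$ be the bottom of the spectrum over all $p$ and $Q$. A narrow wave packet at the Fermi surface costs arbitrarily little energy, so $E$ is also the threshold of each sector.

The bare polaron is $|{\rm FS}\rangle$, with $Q=0$. The bare molecule is $|{\rm M}\rangle=c(\varphi)^\dagger|{\rm FS}\rangle$, with $Q=1$, where $\varphi\propto1/(2k^2+B)$ on $1<|k|<\Lambda$ is normalized. If $\nu$ is the spectral measure of $H(0)-E$ in one of these states, the corresponding residue $Z_{\rm pol}$ or $Z_{\rm mol}$ is

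$$Z=\lim_{\epsilon\downarrow0}\ \limsup_{\Lambda\to\infty}\ \nu([0,\epsilon]). \tag{3}$$

We write $A[u]=\langle u,Au\rangle=\|u\|_A^2$. The letters $C,c$ denote positive absolute constants, and $\asymp$ denotes equality up to such factors. The symbol $o(1)$ refers to $|\eta|\to\infty$, uniformly in $p$ and in $\Lambda\ge e^{4|\eta|}$.

We constantly use $c_kP=(P-k)c_k$ and $c_kH_f=(H_f+\xi_k)c_k$. Let $L$ be either $H_0$ or the free-dimer Hamiltonian $L_*=P^2/2+H_f$. Then

$$\|c(g)u\|\le C\Big\|\frac{g}{1+|k|}\Big\|\,\|u\|_{L+1},\qquad \|c(g)u\|_{L+1}\le C\|g\|\,\|u\|_{L+1}. \tag{4}$$

The first bound is the Pauli bound for $k^2\le2$ and the Schwarz inequality for $k^2>2$. The second follows from the first, $[P,c(g)]=c(kg)$, and $H_f[u]=\int\omega_k\|d_ku\|^2$.

### The pair operator

Let $z=-b-2$, where $b=B$ for $\eta<0$ and $b$ is a large absolute constant for $\eta>0$. Put $R_0=(H_0-z)^{-1}$ and $\Phi=1/G-\Psi R_0\Psi^\dagger$. If $\Phi$ is strictly positive, then $H>z$ and

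$$(H-z)^{-1}=R_0+R_0\Psi^\dagger\,\Phi^{-1}\,\Psi R_0. \tag{5}$$

Let $\mathbb E$ average over a centered Gaussian vector $y\in\mathbb R^2$ of covariance $2t$, and define

$$\mathcal U_y=e^{-tH_f/2+iy\cdot P/2},\qquad g_y=\chi\, e^{-t\xi/2-iy\cdot k/2}.$$

Then $e^{-tH_0}=\mathbb E\,\mathcal U_y^2$ and

$$\Psi\,\mathcal U_y^2\Psi^\dagger=\mathcal U_y\,c(g_y)c(g_{-y})^\dagger\,\mathcal U_y. \tag{6}$$

The Pauli bound gives $\|\Psi e^{-tH_0}\Psi^\dagger\|\le\pi e^t/t$, and hence $\|R_0\Psi^\dagger\|^2\le\pi/(b+1)$.

Let $F_\pm$ be the parts of $F(y)=c(g_y)\mathcal U_yu$ that are even and odd in $y$. Anticommuting the two fields in Eq. (6) yields

$$\Phi=\Delta+\Phi_d+\Xi_+-\Xi_-,\qquad \Xi_\pm[u]=\int_0^\infty e^{tz}\,\mathbb E\|F_\pm\|^2dt, \tag{7}$$

$$\Phi_d=\int\chi\Big[\frac1{2k^2+b}-\frac1{2(k-P/2)^2+b+L_*+1}\Big]dk .$$

The constant $\Delta=1/G-\int\chi/(2k^2+b)$ vanishes for $\eta<0$ and tends to $+\infty$ as $\eta\to+\infty$.

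Let $\Phi_0$ be $\Phi_d$ with $k-P/2$ replaced by $k$. With $x=L_*+1$ and $\vartheta(s)=1-e^{-s}$,

$$\Phi_0=\frac\pi2\ln\frac{1+x/b}{1+x/(b+2\Lambda^2)}=\int_0^\infty e^{-tb}\,\frac{\pi}{2t}\,\vartheta(2t\Lambda^2)\,\vartheta(tx)\,dt. \tag{8}$$

Rearrangement gives $\Phi_0\le\Phi_d$. Averaging over $k\to-k$ and using convexity gives $\Phi_d\le2\Phi_0$.

**Lemma 1.** *If $b$ and $\Lambda^2/b$ exceed an absolute constant, then $\Xi_-\le0.995\,\Phi_0$. In particular, $\Phi\asymp\Delta+\Phi_0+\Xi_++\Xi_-$.*

*Proof.* Let $g_c$ and $g_s$ be $\chi e^{-t\xi/2}$ times $\cos(y\cdot k/2)$ and $\sin(y\cdot k/2)$. Up to a phase,

$$F_-=c(g_c)\,e^{-tH_f/2}\sin\tfrac{y\cdot P}2\,u-c(g_s)\cos\tfrac{y\cdot P}2\,e^{-tH_f/2}u .$$

In the first term, move $e^{-tH_f/2}$ to the left and use the Pauli bound. Its mean square is at most the expectation of

$$\mathbb E\Big[\sin^2\tfrac{y\cdot P}{2}\int e^{-2t\xi}\cos^2\tfrac{y\cdot k}2\,dk\Big]=e^{2t}\frac\pi{2t}\Big[\tfrac14\vartheta(tP^2)+\tfrac16\vartheta(\tfrac23tP^2)\Big].$$

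In the second term, the modes $k^2\le1000$ give a mean square of at most $Cte^t\|u\|^2$. For the other modes, write the cosine as the average of $e^{\pm iy\cdot P/2}$ and move these unitaries to the left. The mean square is then bounded by the expectation, in $e^{-tH_f/2}u$, of the positive one-body operator with kernel

$$\tfrac14e^{t}e^{-t(k^2+k'^2)/2}\big[1-e^{-tk^2}-e^{-tk'^2}+e^{-t(k-k')^2}\big],$$

restricted to those modes.

Divide this kernel by $t|k||k'|$ and bound each angular-momentum component by its trace. The trace is $e^t(\pi/2t)c_l$, where

$$c_l=\frac12\int_0^\infty\frac{ds}s\big[\delta_{l0}(e^{-s}-2e^{-2s})+e^{-3s}I_l(2s)\big]$$

and $I_l$ is the modified Bessel function. The integrals are

$$c_0=\tfrac12\ln(6-2\sqrt5),\qquad c_l=\frac1{2|l|}\Big(\frac{3-\sqrt5}2\Big)^{|l|}\quad(l\ne0),$$

and all are below $0.212$. Since $k^2\le1.002\,\omega_k$ on these modes and $se^{-s}\le\vartheta(2s)/2$, their contribution is at most $e^t(\pi/2t)\frac{17}{160}\vartheta(2tH_f)$.

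Combine the two main contributions with $\|v+v'\|^2\le\frac43\|v\|^2+4\|v'\|^2$. Concavity of $\vartheta$ gives

$$\tfrac13\vartheta(tP^2)+\tfrac29\vartheta(\tfrac23tP^2)+\tfrac{17}{40}\vartheta(2tH_f)\le\tfrac{353}{360}\,\vartheta(tL_*),$$

because the weights add up to $\frac{353}{360}$, while $\frac{13}{27}\le\frac12\cdot\frac{353}{360}$ and $\frac{17}{20}\le\frac{353}{360}$. Including the low modes,

$$\mathbb E\|F_-\|^2\le e^{2t}\Big\langle u,\Big[0.985\,\frac\pi{2t}\vartheta(tL_*)+Ct\Big]u\Big\rangle. \tag{9}$$

By Eq. (8), the times $t\ge5/\Lambda^2$ contribute at most $0.99\,\Phi_0+C/b^2$ to $\Xi_-$. For shorter times, split $u$ at $x=\Lambda^2$. Use Eq. (9) below this value and the Pauli bound $\|F_-\|^2\le C\Lambda^2\|u\|^2$ above it. This contributes at most $C\min(1,x/\Lambda^2)$.

Both errors are absorbed, since $\Phi_0\ge c/b$ and, by concavity, $\Phi_0\ge c\ln(\Lambda^2/b)\min(1,x/\Lambda^2)$. ∎

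### The two free limits

For $\eta>0$ put $E_*=0$, $L=H_0$, and $V=1$. For $\eta<0$ put $E_*=-B-1$, $L=L_*$, and $V=c(\varphi)+c(\varphi)^\dagger$. In both cases $V$ is self-adjoint and unitary. Let $\tilde H=H-E+1$.

**Lemma 2.** *We have $E=E_*+o(1)$ and $\|\tilde H^{-1}-V(L+1)^{-1}V\|=o(1)$.*

*Proof.* It suffices to prove norm convergence of the resolvent at the single point $z$. For $\eta>0$ this follows from Eq. (5) and $\Phi\ge\Delta\to\infty$.

For $\eta<0$, put $\tilde\Phi=2B\Phi/\pi$ and $\Theta=\mathbb 1(L_*+1\le\tau)$, with $\tau$ large and fixed. We first show that

$$\|\tilde\Phi^{-1}-(L_*+1)^{-1}\|=o(1). \tag{10}$$

On the range of $\Theta$, only modes with $k^2\le\tau+1$ can be annihilated. There $\|F_-\|\le C_\tau e^{t/2}|y|\,\|u\|$, so $\Theta\,\Xi_-\Theta\le C_\tau/B^2$. Using $\Xi_-[u]\le1.001\,\Xi_-[(1-\Theta)u]+C\,\Xi_-[\Theta u]$ and Lemma 1,

$$\tilde\Phi\ge\Theta(L_*+1)+0.004\,\tau(1-\Theta)-o(1).$$

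Hence $\tilde\Phi^{-1}\le(L_*+1)^{-1}+C/\tau+o(1)$.

For the opposite bound, let

$$f(k)=\frac{\mathbb 1(M<k^2<M^2)}{\pi k^2\ell},\qquad \ell=\ln M,\qquad \int f=1,\qquad \|kf\|^2=\frac1{\pi\ell}. \tag{11}$$

Take $M>\tau+1$ and a unit vector $w$, and set $u=\Theta(L_*+1)^{-1}w$ and $\tilde u=u-c(f)^\dagger\Psi u$. Then $\Psi\tilde u=0$ and $\|\tilde u-u\|^2_{L_*+1}\le C_\tau/\ell$.

The vector $\tilde u$ has bounded $L_*$ spectrum. Therefore $F(y)=O(e^{t/2}(t+|y|))$ and $\Xi_\pm[\tilde u]=O(B^{-2})$. Also $(\Phi_d-\Phi_0)[\tilde u]=O(1/\Lambda)=O(B^{-2})$. It follows that

$$\tilde\Phi^{-1}[w]\ge2\,{\rm Re}\langle w,\tilde u\rangle-\tilde\Phi[\tilde u]\ge(L_*+1)^{-1}[w]-\tau^{-1}-C_\tau\ell^{-1/2}-o(1).$$

Letting $M\to\infty$ and then $\tau\to\infty$ proves Eq. (10).

The operator $J=(2B/\pi)^{1/2}R_0\Psi^\dagger$ is bounded uniformly, and

$$e^{-tH_0}\Psi^\dagger=\mathbb E\,c(\chi e^{-t\xi+iy\cdot k})^\dagger\,\mathcal U_y^2 .$$

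Since $\|(\mathcal U_y^2-1)\Theta\|\le C_\tau(t+|y|)$, replacing $\mathcal U_y^2$ by $1$ changes $J\Theta$ by $O(B^{-1/2})$. Thus $J\Theta=c(\varphi)^\dagger\Theta+o(1)$.

As $\|R_0\|=o(1)$, Eqs. (5) and (10) give $(H-z)^{-1}=c(\varphi)^\dagger(L_*+1)^{-1}c(\varphi)+o(1)$. Finally, $c(\varphi)(L_*+1)^{-1/2}=o(1)$ by Eq. (4). ∎

For $\eta<0$, removing a fixed bounded region from the support of $\varphi$ and renormalizing changes $V$ by $o(1)$.

**Lemma 3.** *Let $g$ be fixed, bounded, and compactly supported. Then*

*(a) $\|c(g)u\|\le\big(C\|g/(1+|k|)\|+o(1)\big)\|u\|_{\tilde H}$;*

*(b) if $\int g=0$, then $\|c(g)u\|_{\tilde H}\le\big(C\|g\|+o(1)\big)\|u\|_{\tilde H}$.*

*Proof.* Part (a) follows from Lemma 2 and Eq. (4), because $Vc(g)V=\pm c(g)+o(1)$.

For (b), note that $\tilde H\asymp H-z$. By Eq. (5), $(H-z)[u]$ is the minimum of $(H_0-z)[u']+\Phi[\zeta]$ over all decompositions $u=u'+w$ with $w=R_0\Psi^\dagger\zeta$. Take the minimizing one. Since $c(g)$ anticommutes with $\Psi^\dagger$,

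$$c(g)u=c(g)u'+R_0\big[2P\cdot c(kg)-c((2k^2-1)g)\big]w-R_0\Psi^\dagger c(g)\zeta .$$

The first term is controlled by Eq. (4). The $(H_0-z)$ norm of the second is at most

$$C\|c(kg)w\|+C_g\|R_0\|^{1/2}\|w\|\le\big(C\|g\|+o(1)\big)\Phi[\zeta]^{1/2}.$$

Here we used (a) and $(H-z)[w]\le\Phi[\zeta]$. We also used $\|R_0\|=o(1)$ for $\eta<0$, and $\|w\|^2\le C\Phi[\zeta]/\Delta$ for $\eta>0$.

It remains to show that $\Phi[c(g)\zeta]\le(C\|g\|^2+o(1))\Phi[\zeta]$. By Lemma 1 we may treat $\Delta$, $\Phi_0$, and $\Xi_++\Xi_-$ separately, and $\Delta$ is immediate.

The operator $\Phi_0$ is a positive superposition of the operators $x/(x+s)$. Their quadratic forms are $\min\{x[\zeta']/s+\|\zeta-\zeta'\|^2\}$, the minimum being over $\zeta'$. Equation (4) therefore handles $\Phi_0$.

Replacing $\zeta$ by $c(g)\zeta$ multiplies $F(y)$ by $-c(ge^{t\xi/2+iy\cdot k/2})$. This has norm at most $2\|g\|$ for $t$ below some $t_g>0$. Later times contribute at most $C_ge^{-bt_g}\|\zeta\|^2$, which is $o(1)\Phi[\zeta]$ because $\Phi\ge\Delta+c/b$. ∎

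### Decoupling the Fermi surface

Even at strong binding, the contact term couples the dimer to slow fermions with a strength of order one. We remove this coupling by a small rotation of the one-particle space.

Call the modes in $S=\{\omega_k<\sigma_0\}$, with $\sigma_0=1/2$, *soft*. Let $H_S$ and $P_S$ be their energy and momentum, and let $\mathcal F_0$ be the subspace without them. A *soft field* is $d(h)$ or $d(h)^\dagger$ with $h\in L^2(S)$.

We shall work with $K(p)=U^\dagger H(p)U-E\ge0$, where $U$ is a unitary independent of $p$. Write $\|u\|_{p,\epsilon}^2=(K(p)+\epsilon)[u]$, and let $\|\cdot\|^*_{p,\epsilon}$ be the dual norm. We omit $p$ when it is clear.

With $\mathcal P=U^\dagger PU$, we have $K(p+\delta)=K(p)+2\delta\cdot\mathcal P+\delta^2$. Positivity at $p\pm\delta$ implies

$$K(p+\delta)\le2K(p)+2\delta^2,\qquad |\langle v,\mathcal P_iu\rangle|\le\epsilon^{-1/2}\|v\|_{p,\epsilon}\|u\|_{p,\epsilon}. \tag{12}$$

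In particular, the norms at scale $\epsilon$ are comparable for momenta that differ by $O(\sqrt\epsilon)$.

**Lemma 4.** *Given $\lambda_0>0$, for large $|\eta|$ there is a unitary $U$ that commutes with $Q$ and with rotations, satisfies $\|U-1\|\le\lambda_0$, and has the following properties.*

*(i) Let $K_0$ be the restriction of the form $K$ to $\mathcal F_0$. Then $K(p)=K_0(p-P_S)+H_S+W$. Here $W$ is a sum of at most $C$ terms, each being $T(p-P_S)$ times a normal-ordered product of one to four soft fields. Each test function is a monomial in $k$ of bounded degree on the particle or hole part of $S$. Each $T(q)$ acts on $\mathcal F_0$, is affine in $q$, and satisfies $\|\nabla T\|\le\lambda_0$ and*

$$|\langle v,T(q)u\rangle|\le\lambda_0\|v\|_{q,1}\|u\|_{q,1}.$$

*(ii) There is a rotation-invariant unit vector $\Omega\in\mathcal F_0$ within $\lambda_0$ of $|{\rm FS}\rangle$ (for $\eta>0$) or of $|{\rm M}\rangle$ (for $\eta<0$), with the same charge. For $u=\alpha\Omega+w\in\mathcal F_0$ with $w\perp\Omega$,*

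$$K(q)[u]\ge\min(q^2/2,1)|\alpha|^2+\sigma_0\|w\|^2-\lambda_0\|u\|^2. \tag{13}$$

*Proof.* With $f$ from Eq. (11), put $s_0=\mathbb 1_S$, $s_i=k_i\mathbb 1_S$, $f_0=f$, and $f_i=2k_if/k^2$ for $i=1,2$. These six functions are mutually orthogonal, and the $f_a$ are dual to $1,k_1,k_2$.

Let $r$ rotate each $s_a$ toward $-f_a$ by the angle $\arctan(\|s_a\|\|f_a\|)$, and fix the orthogonal complement. Then

$$\int rh=\int k_i\,rh=0\qquad\text{for all }h\in L^2(S). \tag{14}$$

Let $U$ implement $r$, so that $Uc(g)U^\dagger=c(rg)$ and $\|U-1\|\le C\ell^{-1/2}$. By Eq. (14), $U^\dagger\Psi U=c(r^T\chi)$ contains no soft field.

For $m=\xi,k_1,k_2$, the operator $r^Tmr-m$ has finite rank. For $h\in L^2(S)$,

$$rh=h-\sum_a\langle s_a,h\rangle\big[O(1)f_a+O(\ell^{-1})s_a\big],\qquad \langle f_a,mf_{a'}\rangle=O(\ell^{-1}).$$

Its soft-soft block is therefore a combination of products of monomials with coefficients $O(\ell^{-1})$. Its mixed block is $\sum_\alpha|g_\alpha\rangle\langle h_\alpha|$, where the $h_\alpha$ are linearly independent monomials on $S$ and the $g_\alpha$ are bounded combinations of the $f_a$ and $mf_a$. For $m=k_i$ we have $\|g_\alpha\|\le C\ell^{-1/2}$, and Eq. (14) gives $\int rg_\alpha=0$.

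Write $\mathcal P=\hat P-X$, where $X$ collects the mixed and soft-soft blocks for $m=k$. The operator $\hat P$ depends on the soft modes only through $p-P_S$. Expand $\mathcal P^2+U^\dagger H_fU$, move $\hat P$ to the left, and normal order the soft fields. Up to adjoints, the coefficients $T$ are of three types.

1. Bounded operators of norm $O(\ell^{-1/2})$.
2. Operators $c(g)$ with $g$ supported in $M\le k^2\le M^2$ and $\|g/|k|\|=O(\ell^{-1/2})$. They come from $m=\xi$ and from $[\hat P,c(g_\alpha)]$.
3. Operators $\hat P_i\,c(g_\alpha)$ with $g_\alpha$ belonging to $m=k$, and $O(\ell^{-1})\hat P_i$.

Type 2 is bounded by Lemma 3(a) applied to $rg$, since $\|(r-1)g\|\le C\sum_a|\langle f_a,g\rangle|$. For type 3, note that $X$ has no matrix elements within $\mathcal F_0$; its soft vacuum expectation vanishes by rotation symmetry. We may thus replace $\hat P$ by $\mathcal P$ and use Eq. (12), together with Lemma 3(b) for $rg_\alpha$. All bounds are $C\ell^{-1/2}+o(1)$. Choosing $M$ large and then $|\eta|$ large proves (i).

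For (ii), remove $k^2\le M^2$ from the support of $\varphi$ in $V$. Then $V$ preserves $\mathcal F_0$. Put $\Omega=V|{\rm FS}\rangle$. Lemma 2 gives

$$(K+1)^{-1}\le V\big[(L+1)^{-1}+\delta\big]V,\qquad\delta=C\ell^{-1/2}+o(1).$$

Hence $K\ge V[\min(L,1)-4\delta]V$. The vector $|{\rm FS}\rangle$ is an eigenvector of $L$ with eigenvalue at least $q^2/2$. On its orthogonal complement in $\mathcal F_0$, $L\ge\sigma_0$. ∎

A *monomial* $A(p)$ will mean a coefficient $T(p-P_S)$ times at most four soft fields as in Lemma 4. It is odd or even according to the parity of its number of fermion operators. We keep a list of at most $C$ monomials containing those in $W$ and $X$. We close its span under adjoints, $p$ derivatives, deletion of a field, and rotations. All these operations have bounded coefficients.

A soft field has norm at most $C\|h\|$ with respect to $K_0(p-P_S)+H_S+1$. To see this, divide the spectrum of $P_S$ into unit squares. By Eq. (12), $P_S$ may be replaced by a constant on each square and its neighbors. A soft field connects only nearby squares and commutes with $K_0$ at constant argument, so the Pauli bound applies.

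For small $\lambda_0$ it follows that $K+1\asymp K_0(p-P_S)+H_S+1$ and

$$|\langle v,Au\rangle|\le C\lambda_0\,\|v\|_1\|u\|_1\prod\|h\|, \tag{15}$$

for arbitrary test functions $h\in L^2(S)$ in $A$.

For $k\in S$ we have the pull-through formulas

$$\begin{aligned}d_kK(p)&=\big(K(p-k)+\omega_k\big)d_k+\Sigma_k,\\ d_k\mathcal P(p)&=\mathcal P(p-k)d_k+\Sigma_k',\\ d_kA(p)&=-A(p-k)d_k+\Sigma_k''\qquad(A\text{ odd}).\end{aligned} \tag{16}$$

The remainders are combinations of monomials at momentum $p$, with coefficients that are bounded functions of $k$. The first two are odd.

### Induction over energy scales

Fix $\gamma\le1/4$ and put $\sigma_n=\gamma^n\sigma_0$. For $j\ge1$ let $S_j=\{\sigma_j\le\omega_k<\sigma_{j-1}\}$, which has area at most $C\sigma_{j-1}$. Let $\mathcal F_n$ be the subspace with no excitation below $\sigma_n$, $\Pi_n$ its projector, and $K_n$ the restriction of the form $K$ to it.

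The *blocks* of a vector are $u_0=\Pi_0u$ and $u_j=(\Pi_j-\Pi_{j-1})u$. Thus $u_j$ has its softest excitation in $S_j$.

**Proposition.** *For a suitable absolute constant $\gamma$ and all sufficiently small $\lambda_0$, the following hold. For every $p$ and every $u\perp\Omega$,*

$$K(p)[u]\ge\tfrac14\sum_j\sigma_j\|u_j\|^2. \tag{17}$$

*Moreover, $K(0)$ has a null vector $\psi$ with the charge of $\Omega$ and with $\|\psi-\Omega\|^2\le C\lambda_0$.*

*Proof.* Constants $C_\gamma$ may depend on $\gamma$, but constants $C$ do not. We shall choose $\gamma$, then $\lambda=C_\gamma\lambda_0\ge\lambda_0$, and finally $\lambda_0$ small.

Let $A_n$ be the monomial $A$ with its fields restricted to $\omega\ge\sigma_n$. By Eq. (15), $A-A_n$ has form bound $C\lambda_0\sigma_n^{1/2}$ at scale one. Let $\hat k$ be the unit vector with angle $\theta$, and put

$$\bar R_\epsilon(p)=\int d\theta\,\big(K(p-\hat k)+\epsilon\big)^{-1}.$$

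We prove three statements for all $n$.

**(A$_n$)** For every odd monomial,
$$|\langle v,A_nDu\rangle|\le\lambda\sigma_n^{-1/2}\|v\|_{\sigma_n}\|u\|_{\sigma_n}.$$
Here $D$ is either a soft field with $\|h\|=1$ supported in $\omega<\sigma_n$, or the identity regarded as a map from total momentum $p$ to $p-\hat k$. In the second case $A_n$ and the norm of $v$ are taken at $p-\hat k$.

**(B$_n$)** $K_n(q)\ge\frac16\min(q^2,a\sigma_n)$, with $a=10^{-5}$.

**(C$_n$)** $\bar R_{\sigma_{n+1}}(p)\le\gamma^{-2/3}\bar R_{\sigma_n}(p)$.

Statement (A$_0$) follows from Eq. (15). Assume (A$_j$) for $j\le n$, and (B$_j$) and (C$_j$) for $j<n$.

*Step 1: Consequences of the hypotheses.* Let $P_{<j}$ and $H_{<j}$ refer to the modes below $\sigma_j$, and put

$$\hat K_j=K_j(p-P_{<j})+H_{<j}.$$

The difference $K-\hat K_j$ consists of the terms of $W$ that contain a field below $\sigma_j$. Such a field has norm at most $C\sigma_j^{1/2}$. We bound terms with one such field by (A$_j$), and terms with more by Eq. (15). This gives

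$$\pm(K-\hat K_j)\le C\lambda(K+\sigma_j),\qquad j\le n. \tag{18}$$

For small $\lambda$, the operators $K+\epsilon$ and $\hat K_j+\epsilon$ therefore agree within a factor two when $\epsilon\ge\sigma_{j+1}$.

Now apply (C$_i$), …, (C$_{j-1}$) and then (A$_i$). For odd $A$ and $i\le j\le n$,

$$\int d\theta\,\big(\|A(p)u\|^*_{p-\hat k,\sigma_j}\big)^2\le C\lambda^2\Big(\frac{\sigma_i}{\sigma_j}\Big)^{2/3}\frac{\|u\|^2_{p,\sigma_i}}{\sigma_i}. \tag{19}$$

Taking $i=0$ and using Eq. (15) instead gives, for any monomial and $|p-p'|\le2$,

$$\int d\theta\,\big(\|A(p')u\|^*_{p-\hat k,\sigma_j}\big)^2\le C\lambda_0^2\,\sigma_j^{-2/3}\|u\|_{p',1}^2. \tag{20}$$

For $k\in S_j$, replacing $k$ by $k/|k|$ in a norm at scale $\sigma_j$ or larger costs only a factor $C_\gamma$, by Eq. (12).

*Step 2: The blocks nearly decouple.* Let $N_j$ count the excitations in $S_j$. For $w$ in block $j$, with $1\le j\le n$, set $v_k=d_kN_j^{-1}w\in\mathcal F_j$. Then, for every $\zeta$,

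$$\langle w,\zeta\rangle=\int_{S_j}\langle v_k,d_k\zeta\rangle\,dk,\qquad\int_{S_j}\|v_k\|^2_{p-k,\sigma_j}dk\le4\|w\|^2_{p,\sigma_j}. \tag{21}$$

The inequality follows from Eq. (18), because $\hat K_{j-1}$ commutes with $N_j$ and obeys the first formula of Eq. (16) with no remainder.

Take $\zeta=Ku_i$ with $i<j$. Since $d_ku_i=0$ on $S_j$, Eqs. (16), (19), and (21) give

$$|\langle w,Ku_i\rangle|\le C_\gamma\lambda\,\gamma^{(j-i)/6}\|w\|_{\sigma_j}\|u_i\|_{\sigma_i}. \tag{22}$$

On block $j\ge1$ we have $\hat K_{j-1}\ge\sigma_j$, so $K\ge\sigma_j/2$ there. By Eq. (13), the same holds on the part of block $0$ orthogonal to $\Omega$. Summing Eq. (22), we find for $u\in\mathcal F_n$ with $u\perp\Omega$

$$K[u]\ge(1-C_\gamma\lambda)\sum_jK[u_j]\ge\tfrac14\sum_j\|u_j\|^2_{\sigma_j}\ge\tfrac14\sigma_n\|u\|^2. \tag{23}$$

*Step 3: The dressed state.* Let $\psi=\psi^{(n)}$ minimize $K(0)[u]$ over $u\in\mathcal F_n$ with $\langle\Omega,u\rangle=1$, and call the minimum $\mathcal E_n$. By Eq. (23) the minimizer exists and is unique. It is therefore rotation invariant and has the charge of $\Omega$.

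We first note that $\mathcal E_n\le\mathcal E_0\le C\lambda_0$. Indeed, $\inf_pK=0$ and Eq. (15) provide a momentum $q$ and a unit vector $u\in\mathcal F_0$ with $K(q)[u]\le C\lambda_0$. Equation (13) forces $q^2\le C\lambda_0$ and $|\langle\Omega,u\rangle|\ge1/2$. Equation (12) then moves $q$ to zero.

Define

$$y_j(A,\theta)=\sup\big\{|\langle w,A(0)\psi\rangle|:\ w=w_j,\ \|w\|_{\hat k,\sigma_j}\le1\big\}.$$

Let $Y<\infty$ be the supremum of $\gamma^{-j/8}y_j(A,\theta)$ over odd $A$, all $\theta$, and $j\le n$.

For $k\in S$ with $\omega_k\ge\sigma_n$, the Euler equation and Eq. (16) give

$$\big(K_n(-k)+\omega_k\big)d_k\psi=-\Pi_n\Sigma_k\psi .$$

The vector $d_k\psi$ is orthogonal to $\Omega$ by charge conservation. Put $t_i=\|(d_k\psi)_i\|_{-k,\sigma_i+\omega_k}$. Testing the equation with block $i$ of $d_k\psi$ and using Eq. (22),

$$t_i\le CY\gamma^{i/8}+C_\gamma\lambda\sum_l\gamma^{|i-l|/6}t_l,\qquad\text{so}\qquad t_i\le CY\gamma^{i/8}. \tag{24}$$

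To bound $y_j$ for $j\ge1$, apply Eq. (21) to $\zeta=A(0)\psi$ and use the third formula of Eq. (16). Bound the remainder by Eq. (20). Bound $A(-k)(d_k\psi)_i$ by Eq. (19) when $i\le j$, and by its equal-scale case at $\sigma_j$ when $i>j$. The result is

$$\Big(\int y_j^2\,d\theta\Big)^{1/2}\le C_\gamma\Big[\lambda Y\sum_{i\le j}\gamma^{\frac{j-i}6+\frac i8}+\lambda Y\sum_{i>j}\gamma^{\frac i8}+\lambda_0\sigma_j^{1/6}\|\psi\|_1\Big].$$

The right side is at most $C_\gamma\gamma^{j/8}(\lambda Y+\lambda_0\|\psi\|_1)$. The vector $\psi$ and the span of the monomials are rotation invariant, so this average also bounds $y_j$ at each angle. Equation (15) bounds $y_0$. Hence $Y\le C_\gamma\lambda_0\|\psi\|_1$.

Equation (24) now bounds the number of soft excitations:

$$\|\psi-\psi_0\|^2\le\int_S\|d_k\psi\|^2dk\le CY^2\sum_{j\ge1}\sum_i\frac{\sigma_{j-1}\gamma^{i/4}}{\sigma_i+\sigma_j}\le C_\gamma Y^2 .$$

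Moreover, $K(0)[\psi_0]\le\hat K_0[\psi]\le\mathcal E_n+C\lambda_0\|\psi\|_1^2$, and Eq. (13) bounds $\psi_0-\Omega$. Since $\|\psi\|_1^2=\mathcal E_n+\|\psi\|^2$, these estimates close:

$$Y\le C_\gamma\lambda_0,\qquad K(0)[\psi_0]+\|\psi-\Omega\|^2\le C_\gamma\lambda_0. \tag{25}$$

By Eq. (23), for odd $A$ and $w\in\mathcal F_n$,

$$|\langle w,A(0)\psi\rangle|\le C_\gamma\lambda_0\|w\|_{\hat k,\sigma_n}. \tag{26}$$

*Step 4: The dressed state keeps a finite mass.* We claim that, at $p=0$,

$$|\langle w,\mathcal P_1\psi\rangle|^2\le\tfrac16K(0)[w]\qquad\text{for }w\in\mathcal F_n,\ w\perp\Omega. \tag{27}$$

We may assume that $w$ has the charge of $\Omega$.

First let $w\in\mathcal F_0$ with $K(0)[w]=1$, and choose its phase so that $\langle w,\mathcal P_1\psi_0\rangle=-\mu\le0$. Insert $u=\psi_0+sw/\sqrt2$ and $q=(s,0)$ into Eq. (13). By Eqs. (12) and (25),

$$s^2\big(\tfrac32-2\sqrt2\,\mu\big)+Cs^3+C_\gamma\sqrt{\lambda_0}\ge\tfrac12s^2 .$$

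Taking $s$ small and then $\lambda_0$ small gives $\mu^2\le1/7$. Replacing $\psi_0$ by $\psi$ costs $C\lambda_0$, since only $X$ connects different blocks.

For the other blocks we use, at any momentum,

$$|\langle v_l,\mathcal P_1u_i\rangle|\le C_\gamma\,\sigma_{\min(i,l)}^{-1/2}\|v_l\|_{\sigma_l}\|u_i\|_{\sigma_i}. \tag{28}$$

For $l=i$ this is Eq. (12). For $l>i$, only the terms of $X$ with a field below $\sigma_{l-1}$ contribute, and their operator norm is at most $C\sigma_{l-1}^{1/2}$. The case $l<i$ is the adjoint.

Apply Eq. (21) to $\langle w_j,\mathcal P_1\psi\rangle$ and use the second formula of Eq. (16). The vector $v_k$ is orthogonal to $\Omega$ and has at most $j+1$ blocks. Equations (23), (24), and (28) give

$$|\langle v_k,\mathcal P_1(-k)d_k\psi\rangle|\le C_\gamma Y\sqrt{j+1}\;\gamma^{j/8}\sigma_j^{-1/2}\|v_k\|_{-k,\sigma_j}.$$

The remainder contributes at most $C_\gamma Y\|v_k\|_{-k,\sigma_j}$. Integrating over $S_j$,

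$$|\langle w_j,\mathcal P_1\psi\rangle|\le C_\gamma\lambda_0\sqrt{j+1}\;\gamma^{j/8}\|w_j\|_{\sigma_j}.$$

These coefficients are summable. The first inequality in Eq. (23) now proves Eq. (27).

*Step 5: Proof of (B$_n$).* Write $u\in\mathcal F_n$ as $\alpha\psi+w$ with $w\perp\Omega$. Then $K(0)[u]=|\alpha|^2\mathcal E_n+K(0)[w]$ and $|\alpha|\le\|u\|$. Rotation invariance gives $\langle\psi,\mathcal P\psi\rangle=0$.

For $q^2\le4a\sigma_n$, Eqs. (12) and (23) give $2|q\cdot\langle w,\mathcal Pw\rangle|\le K(0)[w]/10$. By Eq. (27), the cross term is at most $\frac45K(0)[w]+\frac56q^2|\alpha|^2$. Therefore

$$K(q)[u]\ge|\alpha|^2\mathcal E_n+\tfrac1{10}K(0)[w]+\tfrac16q^2\|u\|^2. \tag{29}$$

For $q^2>4a\sigma_n$ and $n\ge1$, statement (B$_{n-1}$) gives $\hat K_{n-1}\ge\frac23a\sigma_n$ on $\mathcal F_n$. Equation (18) then gives $K_n\ge a\sigma_n/6$. For $n=0$ we use Eq. (13) instead. This proves (B$_n$).

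By $\inf_pK=0$ and Eq. (18), there are a momentum $q$ and a unit vector $u\in\mathcal F_n$ with $K(q)[u]\le C\lambda\sigma_n$. By (B$_n$), this $q$ lies in the range of Eq. (29). Then $\|w\|^2\le C\lambda$ and $|\alpha|\ge1/4$, so

$$\mathcal E_n\le C\lambda\sigma_n\le\sigma_{n+1}. \tag{30}$$

*Step 6: Proof of (C$_n$).* Put $\sigma=\sigma_n$ and $\epsilon=\sigma_{n+1}$. Up to absolute factors, we may replace $K$ by $\hat K_n$. Diagonalize $P_{<n}$ and $H_{<n}=e$, and put $q=p-\hat k-P_{<n}$. By (B$_n$),

$$\frac1{K_n(q)+e+\epsilon}\le C\Big[1+\frac{\sigma\,\mathbb 1(q^2\le\sigma)}{\epsilon+q^2}\Big]\frac1{K_n(q)+e+\sigma}.$$

As $\theta$ varies, $q$ runs over a unit circle. The second term in the bracket has $\theta$ integral at most $C\gamma^{-1/2}\sigma^{1/2}$.

If that term is not identically zero, the arc $q^2\le4\sigma$ has length at least $\sigma^{1/2}$. On this arc all the resolvents at scale $\sigma$ are comparable, by Eq. (12). Hence $\bar R_\epsilon\le C\gamma^{-1/2}\bar R_\sigma$, which gives (C$_n$) for small $\gamma$.

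*Step 7: Proof of (A$_{n+1}$).* Replacing $A_{n+1}$ by $A_n$ changes the constant by at most $C_\gamma\lambda_0$. Factor $\mathcal F$ into $\mathcal F_n$ and the Fock space of the modes below $\sigma$. With $q=p-P_{<n}$, write

$$u=\psi\otimes\alpha+w,\qquad\alpha=\mathbb 1(q^2\le\sigma)\langle\Omega,u\rangle,$$

where the inner product is taken in the first factor. We claim that

$$\|\alpha\|\le\epsilon^{-1/2}\|u\|_\epsilon,\qquad\|w\|_\sigma\le C\|u\|_\epsilon. \tag{31}$$

The first bound is immediate. For $q^2\le\sigma$, Eqs. (12) and (30) give $(K_n(q)+e+\epsilon)[\psi]\le C(q^2+e+\epsilon)$, while (B$_n$) gives $K_n(q)\ge cq^2$. Thus $\|w\|_\epsilon\le C\|u\|_\epsilon$. For every $q$ we also have $K_n(q)[w]\ge c\sigma\|w\|^2$, by Eq. (23) or by (B$_n$). This proves Eq. (31).

Decompose $v=\psi\otimes\alpha'+w'$ in the same way. The matrix element $\langle v,A_nDu\rangle$ splits as follows.

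- The term with $\psi$ on both sides vanishes, since $A_n$ is odd.
- The term with $w'$ and $w$ is at most $C\lambda\sigma^{-1/2}\|v\|_\epsilon\|u\|_\epsilon$, by (A$_n$) and Eq. (31).
- In the term with $w'$ and $\psi\otimes\alpha$, the operator $D$ acts only on $\alpha$. It does not increase the norm, and it moves $q$ to within $2\sqrt\sigma$ of the unit circle. Use $A_n(q)=A_n(0)+q\cdot\nabla A_n$ and Eqs. (12) and (26). This term is at most $C_\gamma\lambda_0\|w'\|_\sigma\|\alpha\|$.
- The last term is treated in the same way, with $A_n^\dagger$ and $D^\dagger$ acting on $\psi\otimes\alpha'$.

Altogether, (A$_{n+1}$) holds with the constant $C\gamma^{1/2}\lambda+C_\gamma\lambda_0$. Choose $\gamma$ so that $C\gamma^{1/2}\le1/2$ and Step 6 applies, and set $\lambda=2C_\gamma\lambda_0$. For small $\lambda_0$ the induction closes.

Finally, $\Pi_nu\to u$ in the form norm, because $\Pi_n$ commutes with $\hat K_0$ and $\hat K_0+1\asymp K+1$. Hence Eq. (23) implies Eq. (17). By Eqs. (25) and (30), a weak limit point of the $\psi^{(n)}$ is the required null vector. ∎

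## III. RESULTS AND DISCUSSION

**Theorem.** *There are absolute constants $\eta_0$ and $C$ such that the following holds for $|\eta|\ge\eta_0$ and every $\Lambda\ge e^{4|\eta|}$.*

*(a) The energy $E$ is a simple eigenvalue of $H(0)$. The ground state has $Q=0$ for $\eta\ge\eta_0$ and $Q=1$ for $\eta\le-\eta_0$. Its squared overlap with $|{\rm FS}\rangle$ or $|{\rm M}\rangle$, respectively, is at least $1/2$ and equals $1-o(1)$.*

*(b) No other charge sector has an eigenvector of energy $E$, at any total momentum. For $0<\epsilon\le1$, the other bare state has spectral weight at most $C\epsilon\ln(2/\epsilon)$ in $[E,E+\epsilon]$.*

*In the zero-range limit, therefore,*

$$\begin{aligned}&Z_{\rm pol}\ge\tfrac12,\quad Z_{\rm mol}=0&&\text{for }\eta\ge\eta_0,\\ &Z_{\rm pol}=0,\quad Z_{\rm mol}\ge\tfrac12&&\text{for }\eta\le-\eta_0,\end{aligned} \tag{32}$$

*and the nonzero residue tends to one as $|\eta|\to\infty$.*

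*Proof.* By the Proposition, $U\psi$ is a ground state. Equation (17) excludes every null vector orthogonal to $\Omega$. This gives simplicity and the first claim in (b). Lemma 4 allows $\lambda_0\to0$ as $|\eta|\to\infty$, which gives the overlap.

Let $u$ be $U^\dagger$ applied to the other bare state. For $k\in S$, the operator $Ud_kU^\dagger-d_k$ is bounded uniformly, and so is $\varphi(k)$. Hence $\|d_ku\|\le C$ and $\|u_j\|^2\le C\sigma_j$. Equation (17) holds on the whole charge sector of $u$, so

$$\langle u,(K+\epsilon)^{-1}u\rangle\le\sum_j\frac{\|u_j\|^2}{\sigma_j/4+\epsilon}\le C\ln\frac2\epsilon .$$

The weight in $[E,E+\epsilon]$ is at most $2\epsilon$ times this quantity. All bounds are uniform in $\Lambda$, so Eq. (32) follows from Eq. (3). ∎

The function $Z_{\rm pol}(\eta)$ vanishes on a half-line without vanishing identically. It is therefore nonanalytic at the finite coupling where that half-line ends, and the same holds for $Z_{\rm mol}$. In this sense the transition reported in Ref. [9] is exact. The ground state cannot be a mixture of the two quasiparticles at all couplings, as the crossover picture of Ref. [11] would suggest.

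Lemma 2 also shows that the ground-state energy is $-\varepsilon_B-\varepsilon_F+o(\varepsilon_F)$ at strong binding. This is the energy of a dimer formed by taking one fermion from the Fermi surface.

Our $Z_{\rm pol}$ is the residue at the bottom of the spectrum. The nonzero $Z$ factor computed in Ref. [9] on the molecular side belongs to a metastable polaron at higher energy, and does not conflict with Eq. (32).

Step 6 shows why the transition can be sharp in 2D. A quasiparticle of finite mass can recoil at energy $\epsilon$ only against an arc of the Fermi surface of length $\sqrt\epsilon$. This makes the couplings between energy shells in Eq. (22) summable. The gain is absent for a static impurity and in one dimension, where the orthogonality catastrophe occurs.

We have not evaluated $\eta_0$, and the constants of the proof would place it far from the numerical $\eta_c$. The theorem does not show that there is only one transition point, or that the energy has a kink there. For these questions the numerical results [8–10] remain the best evidence.

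## IV. CONCLUSION

We have proved that the mass-balanced 2D Fermi polaron with zero-range attraction has two distinct ground-state phases. At weak coupling the ground state is a polaron and there is no molecule pole at threshold. At strong coupling the roles are reversed. The result holds for an infinite Fermi sea, includes all p-h excitations, and needs no resummation of a diagrammatic series. A rigorous determination of the critical coupling and of the order of the transition remains open.
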